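\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\N{\mathbb{N}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\bk{{\mathbf{k}}}
\def\be{{\mathbf{e}}}
\def\id{{\mathrm{id}}}
\def\Alt{{\mathrm{Alt}}}
\newcommand{\sm}{\smallsetminus}

\title{Rectangle exchanges, recurrence and undecidability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A rectangle exchange map cuts a square into finitely many rectangles and rearranges them by translations. Over every real quadratic field, we construct such a map with a non-recurrent orbit that avoids the discontinuities, answering a question of Gowers. We then show that these maps simulate arbitrary computations. No algorithm distinguishes the maps with no periodic point from those for which almost every point is periodic, and the area of the periodic set can be a non-computable number. In particular, quadratic rectangle exchanges need not admit a finite renormalization scheme.
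\end{abstract}
\maketitle

\section{Preliminary remarks}
The starting point of this article is Hooper's work on Truchet tilings \cite{H11} and the associated rectangle exchange maps \cite{H13}. There, renormalization is used to determine whether almost every orbit closes up. We ask whether any method can settle this for all rectangle exchanges, and show that none can.

Apart from textbook facts, the proofs quote two results: the universality of counter machines \cite{Mi67} and an ergodicity theorem of Conze and Keane \cite{CK76}. Each is stated where it is used. Our maps are specially built, and we make no claim about generic parameters.

\section{Introduction}
Let $U=[0,1)^2$. A {\em rectangle exchange map} is a bijection $T:U\to U$ which is a translation on each piece of a finite partition of $U$ into rectangles $[x_0,x_1)\times[y_0,y_1)$. It is {\em defined over} a field $K\subset\R$ if the corners and the translation vectors lie in $K^2$. A point is {\em regular} if its two-sided orbit never touches an edge of a piece. The orbit of a regular point does not depend on boundary conventions.

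Maps defined over $\Q$ have finite order, so quadratic fields are the first case of interest. {\em Throughout the paper, $K$ is an arbitrary fixed real quadratic field.}

Gowers \cite{G00} asked whether all rectangle exchanges are recurrent; see \cite[\S1.5]{H13}. Almost every point is recurrent by Poincar\'e's theorem, so we take the question to be whether every point, or at least every regular point, comes back arbitrarily close to itself. This is so for interval exchanges. It fails in the plane.

\begin{theorem}[Non-recurrence Theorem]\label{thm:rec}
There is a rectangle exchange map $T$ over $K$ with a regular point $z$ whose orbit is infinite and discrete. In particular, $\inf_{n\neq 0}|T^n(z)-z|>0$.
\end{theorem}

The mechanism behind this example can be nested, and it then performs arbitrary computations. This gives our main result.

\begin{theorem}[Undecidability Theorem]\label{thm:und}
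There is an algorithm which converts a Turing machine $M$ into a rectangle exchange map $T_M$ over $K$ with the following properties.
\begin{enumerate}
\item If $M$ halts, then almost every point of $U$ is periodic under $T_M$.
\item If $M$ does not halt, then $T_M$ has no periodic point.
\end{enumerate}
Moreover, for rectangle exchange maps over $K$, the property that almost every point is periodic is $\Pi^0_2$-complete, and ergodicity with respect to area is undecidable.
\end{theorem}

The difficulty is already present in a single map.

\begin{theorem}\label{thm:single}
There is a rectangle exchange map $T$ over $K$ for which the following statements hold.
\begin{enumerate}
\item No algorithm decides whether a given regular point of $U\cap K^2$ is periodic.
\item The area of the set of periodic points is not a computable number. In particular, it is transcendental.
\end{enumerate}
\end{theorem}

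Renormalization describes a map through return maps which are shrunken copies of maps from a list. When the list is finite, we speak of a {\em finite renormalization scheme}. The definition is in Section \ref{sect:schemes}.

\begin{corollary}\label{cor:ren}
The map of Theorem \ref{thm:single} belongs to no finite renormalization scheme.
\end{corollary}

Here is the idea of the proofs. Translate a torus along a closed direction of negative slope, and watch the returns to a square. A line passing at distance $\epsilon$ from the lower left corner meets the square in a segment of length about $\epsilon$. So the return map moves points near the corner by amounts comparable to their distance from it. With a quadratic rotation number, the return map commutes near the corner with a contraction $z\mapsto\lambda z$. Two such tori, used in turn, push a point into the corner forever. This proves Theorem \ref{thm:rec}.

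With more tori, one exchange can run a copy of a given map in each of infinitely many squares $Q,\lambda Q,\lambda^2Q,\ldots$ at once. We call this {\em zooming}. Zooming $d$ times produces small squares indexed by $(k_1,\ldots,k_d)\in\N^d$, whose size depends only on $k_1+\cdots+k_d$. Thus moving a token from one counter to another is a translation, and a counter machine can be run without any expansion. When the machine accepts, it reverses the direction of time for an ergodic map. Such a mirror, however small, makes every orbit of that map close up.

\subsection{Motivation}
Pete \cite{P08} and Hooper \cite{H11} proved that the curves of certain random tilings, each determined by two sequences of signs, are almost surely closed. When the sequences code rotations, the curves are orbits of a rectangle exchange. Hooper \cite{H13} showed that for almost every map in this family almost every point is periodic, while for some irrational parameters the periodic set has arbitrarily small area. Renormalization has also determined the periodic set of other piecewise isometries; see for instance \cite{AKT01} and \cite{S14}.

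In dimension one there is a general theory over quadratic fields. Boshernitzan and Carroll \cite{BC97} proved that repeated induction of a minimal quadratic interval exchange yields finitely many maps up to scale. Boshernitzan \cite{Bo88} gave an algorithm testing interval exchanges of rank two, which include the quadratic irrational ones, for aperiodicity and minimality. Lowenstein and Vivaldi \cite{LV14} observed that the known planar examples point toward a version of the Boshernitzan--Carroll theorem for polygon exchanges. Corollary \ref{cor:ren} rules out such a version, in the recursive tiling sense used there, and Theorem \ref{thm:und} rules out a planar test for aperiodicity.

Piecewise {\em affine} maps of the square have long been known to simulate Turing machines \cite{Mo90}. They read their tape by expanding it. Rectangle exchanges are locally isometric and have zero entropy \cite{GH97}, so that method is not available. Closer to our setting, Reif, Tygar and Yoshida \cite{RTY94} proved undecidability for systems of flat mirrors with irrational coordinates, in which partially reflecting surfaces may split a ray.

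Several ingredients come from elsewhere. That a return map of a rectangle exchange can have infinitely many pieces is an observation of Hubert \cite[\S6.1]{GP04}. Describing the returns of a quadratic rotation by Galois conjugation is classical. Computing, acting and then undoing the computation is Bennett's method \cite{Be73}. The use of commutators as logical gates is due to Maurer and Rhodes \cite{MR65} and Barrington \cite{Ba89}. We make machines reversible by touring their configuration trees, as in \cite{LMT00}.

\subsection{Outline}
Section \ref{sect:regions} fixes notation. Section \ref{sect:slides} computes the return map near a corner and proves Theorem \ref{thm:rec}. Section \ref{sect:zoom} develops zooming, and Section \ref{sect:comp} uses it to run counter machines. The remaining results are proved in Section \ref{sect:periodic}.

\section{Exchanges of regions}\label{sect:regions}
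Write $t\mapsto t'$ for the Galois conjugation of $K$. Fix a unit $\lambda\in(0,1)$ of $K$ with $\lambda'=\lambda^{-1}$; the square of any unit in $(0,1)$ will do. The trace $\lambda+\lambda^{-1}$ is an integer at least $3$, so $\lambda<\frac25$. Let
$$A=\Z+\Z\lambda \qquad\text{and}\qquad \Lambda_N=\tfrac1N A\times \tfrac1N A\quad (N\geq 1).$$
The set $A$ is a dense subring of $\R$ in which $\lambda$ is invertible. We write $\N=\{0,1,\ldots\}$.

A {\em box} is a rectangle $[x_0,x_1)\times[y_0,y_1)$ with corners in $K^2$. If $F$ is a finite set, the planes $\R^2\times\{s\}$, $s\in F$, are called {\em sheets}. A {\em region} is a finite union of boxes lying in sheets. An {\em exchange} is a bijection of a region which, on each box of some finite partition, is a translation by a vector of $K^2$ together with a possible change of sheet. We write $f\sqcup g$ for the map acting as $f$ and $g$ on disjoint copies of their domains. To {\em swap} two disjoint boxes which are translates of each other is to interchange them by translations.

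An exchange is {\em balanced} if it is a product of exchanges which are involutions. Permutations of sheets are balanced. So is $T\sqcup T^{-1}$ for any exchange $T$, since it is the product of $(z,1)\leftrightarrow(Tz,2)$ and $(z,1)\leftrightarrow(z,2)$.

\begin{lemma}[Padding]\label{lem:pad}
Let $g$ be a bijection of a non-empty region $H$, and let $W\supset H$ be a region. There is a balanced exchange $J$ of $W$ such that every orbit of $(g\sqcup\id)\circ J$ meets $H$, and the first return map to $H$ is $g$.
\end{lemma}
\begin{proof}
Suppose that $W\sm H$ is a single box $B$ with a translate $B_0\subset H$, and let $J$ swap $B$ with $B_0$. The new map sends $z\in B_0$ into $B$ and then to $g(z)$, and it agrees with $g$ on $H\sm B_0$. In general, cut $W\sm H$ into small boxes and add them one at a time.
\end{proof}

Any region can be {\em packed} into $U$: scale it by a power of $\lambda$, and translate its sheets by vectors of $A^2$ onto subsets of $U$ with disjoint closures. A packed exchange extends to a rectangle exchange map of $U$, either by the identity or by padding.

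\section{Slides}\label{sect:slides}
\subsection{The return map near a corner}
Let $v=(a,-b)$ with $a,b\in K$ positive. The {\em slide} along $v$ is the exchange $T_v$ of $X_v=[0,a)\times[0,b)$ given by
$$T_v(z)=z+\lambda v \pmod{a\Z\times b\Z}.$$
It preserves $\ell_v(x,y)=x/a+y/b$ modulo $1$. Define
$$B_v=[0,\tfrac a2)\times[0,\tfrac b2),\qquad R_v=\big[0,(\lambda^{-1}-1)a\big)\times\big[b,\lambda^{-1}b\big),\qquad R_v^*=\bigcup_{k\in\Z}\lambda^kR_v .$$
Fix an integer $q>1+3\lambda^{-2}$.

\begin{lemma}[Slide Lemma]\label{lem:slide}
Almost every orbit of $T_v$ meets $B_v$. Every $z\in B_v\sm\{0\}$ returns to $B_v$ in both time directions, and its first return has the form $g_v(z)=z+tv$ with $t=t_v(z)\in A$. If also $\ell_v(z)<\frac12$, then the following statements hold.
\begin{enumerate}
\item If $z\in\lambda^kR_v$, then $t=\lambda^k$.
\item We have $z\in R_v^*$ if and only if $tt'\equiv1\pmod q$. This condition depends only on the class of $t$ in $A/qA$.
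\end{enumerate}
\end{lemma}
\begin{proof}
In the coordinates $\xi=x/a$ and $\eta=y/b$, the slide adds $(\lambda,-\lambda)$ modulo $\Z^2$. Each half orbit is dense in a circle $\xi+\eta\equiv s$. If $s\not\equiv0$, this circle meets $B_v$ in an arc of positive length. On $B_v$ we have $0\leq\xi+\eta<1$, so returns preserve $\xi+\eta$ exactly. A return at time $n$ therefore lands at $(\xi+t,\eta-t)$ for some $t\in n\lambda+\Z$. This proves the first two assertions.

Suppose $0<\xi+\eta<\frac12$. Then $n$ is a return time exactly when $n\lambda+\Z$ meets $[-\xi,\eta]$. For $t\in n\lambda+\Z$ we have
$$t'=t+n\Delta,\qquad\text{where }\Delta=\lambda^{-1}-\lambda>2.$$
On $A\cap[-\xi,\eta]$, the numbers $t'$ and $n$ thus have the same sign and the same ordering. So $t_v(z)$ is {\em the element of $A\cap[-\xi,\eta]$ with least positive conjugate}. Call this element $t(\xi,\eta)$. It is defined for all non-zero $(\xi,\eta)\in[0,\infty)^2$. Since $\lambda A=A$ and $\lambda'>0$,
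\begin{equation}\label{eq:scale}
t(\lambda\xi,\lambda\eta)=\lambda\, t(\xi,\eta).
\end{equation}

There is one $u\in n\lambda+\Z$ with $0<u'<1$ for each $n\neq0$, and none for $n=0$. These elements $u=u'-n\Delta$ decrease as $n$ increases. For $n=-1$ we get $\lambda^{-1}$, and for $n=1$ we get $1-\lambda^{-1}$. So none lies strictly between these two numbers.

Now let $1\leq\eta<\lambda^{-1}$, so that $1\in[-\xi,\eta]$. If $\xi<\lambda^{-1}-1$, it follows that $t(\xi,\eta)=1$. Otherwise $1-\lambda^{-1}\in[-\xi,\eta]$. Then $t(\xi,\eta)$ is one of the elements $u$ above, and it is negative because $\eta<\lambda^{-1}$. It is also negative when $\eta=0$. By \eqref{eq:scale}, this proves (1), and shows that the integer $tt'$ equals $1$ on $R_v^*$ and is negative elsewhere.

To finish (2) it suffices to show $|tt'|<3\lambda^{-2}$. By \eqref{eq:scale} we may assume $1\leq\xi+\eta<\lambda^{-1}$. Then $[-\xi,\eta]$ contains some $u\in2\lambda+\Z$, and $u'=u+2\Delta$ lies in $(0,3\lambda^{-1})$. Hence $0<t'<3\lambda^{-1}$ and $|t|<\lambda^{-1}$.
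\end{proof}

\subsection{A non-recurrent orbit}
\begin{proof}[Proof of Theorem \ref{thm:rec}]
Let $c=1/(1-\lambda^2)$, so that $1+\lambda^2<c<\frac65$ and $\lambda^2c=c-1$. Set
$$p=(c,c),\qquad v=(1,-1-\lambda^2),\qquad w=(2,-\lambda^2).$$
Then $p\in R_v$ and $\lambda^2p\in R_w$, and the points $p+v$ and $\lambda^2p+w$ coincide. Call this point $r$. By the Slide Lemma, for all large $k$,
$$g_v(\lambda^kp)=\lambda^kr=g_w(\lambda^{k+2}p).$$
The square $B=[0,\lambda^3)^2$ lies in both $B_v$ and $B_w$. Let $\sigma$ swap its two copies in $W=X_v\sqcup X_w$, and define
$$T_0=\sigma\circ(T_v\sqcup T_w^{-1}).$$
For large $k$, the points $\lambda^kp$ and $\lambda^kr$ lie in $B$. The orbit of $\lambda^kp\in X_v$ follows $T_v$ until it reaches $\lambda^kr$, where it is transferred to $X_w$. It then follows $T_w^{-1}$ until it reaches $\lambda^{k+2}p$, where it is transferred back. During this round trip $\ell_v\equiv\lambda^k\ell_v(p)$ in $X_v$ and $\ell_w\equiv\lambda^k\ell_w(r)$ in $X_w$, modulo $1$. These numbers are positive and tend to zero with $\lambda^k$.

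Fix a large $k$ and let $z=\lambda^kp\in X_v$. Its forward orbit is infinite. Every accumulation point satisfies $\ell_v\in\Z$ or $\ell_w\in\Z$, according to its sheet, and no point of the forward orbit does. So the forward orbit is discrete.

To control the past, choose a box $V\subset W$ with corners in $A^2$ which contains $z$ and no $T_0^n(z)$ with $n\geq1$. On $W\times\{1,2\}$, let $T$ be $T_0\sqcup T_0^{-1}$ followed by the swap of the two copies of $V$. For $n\geq1$,
$$T^n(z,1)=(T_0^nz,1)\qquad\text{and}\qquad T^{-n}(z,1)=(T_0^nz,2).$$
So the full orbit of $(z,1)$ is discrete. Pack $T$ into $U$ and extend it by the identity.

All corners and translation vectors of the resulting map may be taken in $A^2$. The element $1-\lambda^2=\lambda\Delta$ has norm $-\Delta^2\neq\pm1$, so $c\notin A$. Hence no point of our orbit has a coordinate in $A$, and the orbit is regular.
\end{proof}

\section{Self-similar return maps}\label{sect:zoom}
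\subsection{Realizable maps}
We will build complicated maps as return maps of exchanges. Condition (iii) below ensures that the auxiliary machinery has no dynamics of its own, up to measure zero.

\begin{definition}\label{def:real}
A bijection $g$ of a region $H$ is {\em induced} if there are an exchange $T$ of a region $W\supset H$ and an integer $N$ such that
\begin{enumerate}
\item[(i)] both $g$ and $T$ move every point by a vector in $\Lambda_N$;
\item[(ii)] at every point of $H\sm\Lambda_N$, the first return of $T$ to $H$ exists and agrees with $g$;
\item[(iii)] the $T$-orbit of almost every point of $W$ meets $H$.
\end{enumerate}
If $T$ can be chosen balanced, then $g$ is {\em realizable}.
\end{definition}

Here $\Lambda_N$ is removed from every sheet. We may replace $N$ by any multiple, and we may move the boxes of $W\sm H$ to new positions and sheets. By Poincar\'e recurrence, almost every orbit in (iii) meets $H$ in both time directions.

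\begin{lemma}[Closure]\label{lem:closure}
The following statements hold.
\begin{enumerate}
\item The induced maps of $H$ form a group, and the realizable maps form a normal subgroup.
\item Both classes are closed under disjoint unions, and under conjugation by maps $z\mapsto cz+u$ with $0<c\in K$ and $u\in K^2$.
\item If (i)--(iii) hold with a realizable map in place of the exchange $T$, then $g$ is realizable.
\item If $g$ is a bijection of a non-empty region and $g\sqcup\id$ is realizable, then so is $g$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $T$ induces $g$, then $g$ permutes $H\sm\Lambda_N$ by (i), and so $T^{-1}$ induces $g^{-1}$. Suppose $T_1,\ldots,T_m$ induce $g_1,\ldots,g_m$ on copies $H_1,\ldots,H_m$ of $H$. Let $\sigma$ carry $H_i$ to $H_{i+1}$ cyclically and fix everything else. Then $\sigma\circ(T_1\sqcup\cdots\sqcup T_m)$ induces $g_m\cdots g_1$ on $H_1$. This exchange is balanced if every $T_i$ is. It is also balanced if $m=3$, $T_3=T_1^{-1}$ and $T_2$ is balanced. This proves (1).

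Statement (2) is immediate. Statement (3) holds because a first return map of a first return map is a first return map, and because the orbit of a null set under an exchange is null. Statement (4) follows from (1), (3) and Lemma \ref{lem:pad}.
\end{proof}

By (2) and (4), we may borrow spare sheets during a construction, provided the final map fixes them pointwise.

\subsection{Zoom Theorems}
Let $Q=[\frac12,1)^2$. The squares $\lambda^kQ$, $k\in\N$, are disjoint, and
$$h_k(z)=\tfrac12\lambda^k\big(z+(1,1)\big)$$
maps $U$ onto $\lambda^kQ$. Given a bijection $g$ of $U\times F$, its {\em zoom} $Zg$ is the bijection of $U\times F$ which acts as $h_kgh_k^{-1}$ on each $\lambda^kQ\times F$ and fixes all other points. The operation $Z$ is a group homomorphism.

\begin{theorem}[Self-similar swaps]\label{thm:swap}
Let $R,R'\subset U$ be boxes which are translates of each other and whose closures miss the coordinate axes. Let $s,s'\in F$, and suppose that the boxes $\lambda^kR\times\{s\}$ and $\lambda^kR'\times\{s'\}$, $k\in\N$, are all disjoint. Then the involution of $U\times F$ which swaps $\lambda^kR\times\{s\}$ with $\lambda^kR'\times\{s'\}$ for every $k\in\N$ is realizable.
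\end{theorem}

\begin{theorem}[Zoom]\label{thm:zoom}
If $g$ is realizable, then so is $Zg$.
\end{theorem}

All constructions in this section and the next are effective. From exchanges witnessing the hypotheses, one can compute an exchange witnessing the conclusion. The only choices involved are subdivisions of boxes, thresholds given by inequalities in $K$, and words in finite groups.

\subsection{Proofs of the Zoom Theorems}
Replacing $v$ by $\lambda^nv$ does not change $R_v^*$, and for large $n$ it puts $B_v$ inside $U$. After this replacement, extend $g_v$ by the identity and $t_v$ by zero to the rest of $U$, including the origin. The Slide Lemma then gives the following for every original $v$.
\begin{equation}\label{eq:move}
\text{Some induced map of $U$ translates $\lambda^kR_v$ by $\lambda^kv$ for all large $k$.}
\end{equation}

Call $E\subset U$ {\em testable} if the map which cyclically permutes three sheets over $E$, and fixes all other points, is realizable. Boxes are testable. Complements of testable sets are testable, by composing with a constant $3$-cycle. The commutator of $(1\,2\,3)$ over $E$ with $(3\,4\,5)$ over $E'$ is a $3$-cycle over $E\cap E'$. So the testable sets form a Boolean algebra.

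Call a box $[x_0,x_1)\times[y_0,y_1)\subset U$ {\em narrow} if $x_1\leq2x_0$ and $y_1\leq2y_0$.

\begin{lemma}[Tests]\label{lem:test}
If $R$ is narrow and $k_0\geq0$, then $\bigcup_{k\geq k_0}\lambda^kR$ is testable.
\end{lemma}
\begin{proof}
We first show that $R_v^*\cap U$ is testable. We may assume $B_v\subset U$. Let $\Omega=A/qA$. Each step of $T_v$ changes $\xi=x/a\in[0,1)$ by $\lambda$ or $\lambda-1$, and the total change up to the first return is $t_v(z)$. Recording these changes in a sheet label, we see that
$$f(z,r)=\big(g_v(z),\,r+t_v(z)\big)$$
is an induced map of $U\times\Omega$. Conjugate the constant $3$-cycle $(0\ 1\ 2)$ of $\Omega$ by $f$. By normality, the map $(z,r)\mapsto(z,\pi_{t_v(z)}(r))$ is realizable, where $\pi_t$ is the $3$-cycle $(-t,\ 1-t,\ 2-t)$. The permutations $\pi_t$, $t\in\Omega$, are distinct.

Let $\Gamma$ be the group of functions $\gamma:\Omega\to\Alt(\Omega)$ for which applying $\gamma(t_v(z))$ to the sheets over each point $z$ is a realizable map. It contains the constants and the function $t\mapsto\pi_t$. Fix $t_0\in\Omega$. For $I\subset\Omega\sm\{t_0\}$, let
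$$\Gamma_I=\{\gamma(t_0)~:~\gamma\in\Gamma\text{ is trivial on }I\}.$$
Conjugation by constants shows that $\Gamma_I$ is normal in the simple group $\Alt(\Omega)$. If $I=\{t\}$, it contains $\pi_{t_0}\pi_t^{-1}\neq1$, so it is the whole group. Since $\Gamma_{I\cup I'}\supset[\Gamma_I,\Gamma_{I'}]$, it is the whole group for $I=\Omega\sm\{t_0\}$ too. Thus every level set of $t_v$ modulo $qA$ is testable. By statement (2) of the Slide Lemma, $R_v^*\cap[0,\epsilon)^2$ is testable for small positive $\epsilon\in K$. The rest of $R_v^*\cap U$ is a finite union of boxes.

We have shown that for all positive $x,y\in K$, the set
$$D(x,y)=U\cap\bigcup_{k\in\Z}\lambda^k\big([0,x)\times[y,\lambda^{-1}y)\big)$$
is testable. Let $R=[x_0,x_1)\times[y_0,y_1)$ be narrow. The intervals $\lambda^k[y,\lambda^{-1}y)$ are disjoint for each $y$, and so are the intervals $\lambda^k[x_0,x_1)$. Hence
$$\big(D(x_1,y_0)\sm D(x_0,y_0)\big)\cap\big(D(x_1,\lambda y_1)\sm D(x_0,\lambda y_1)\big)=U\cap\bigcup_{k\in\Z}\lambda^kR.$$
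This differs from the desired set by finitely many boxes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:swap}]
By subdividing, we may assume $R$ and $R'$ are narrow. Let $R_1,R_2$ be the left and right halves of $R$, and let $R_3,R_4$ be those of $R'$. Place copies $R_5,R_6$ of $R_1$ in two spare sheets. Each permutation of $\{1,\ldots,6\}$ acts by permuting the six boxes $\lambda^kR_i$, in their sheets, by translations for every $k\in\N$. We must realize $(1\,3)(2\,4)$. The $3$-cycles $(i\,5\,6)$ with $i\leq4$ generate the alternating group, so it suffices to realize these.

Let $(x_i,y_i)$ be the lower left corner of $R_i$, and let $v_i=(2-x_i,-y_i)$. Since $R_i$ is narrow, $R_i\subset R_{v_i}$. The box $R_i+v_i$ does not depend on $i$. Applying \eqref{eq:move} to $v_i$ and its inverse to $v_1$, we get an induced map of $U$ which translates $\lambda^kR_i$ onto $\lambda^kR_1$ for all $k\geq k_0$, for some $k_0$. Let $f$ act by this map on the sheet of $R_i$ and trivially on the others.

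Let $\tau$ cyclically permute the sheets of $R_i$, $R_5$ and $R_6$ over $\bigcup_{k\geq k_0}\lambda^kR_1$. It is realizable by Lemma \ref{lem:test}, and so $f^{-1}\tau f$ is realizable. This map acts as $(i\,5\,6)$ at the scales $k\geq k_0$ and fixes everything else. At the finitely many remaining scales, $(i\,5\,6)$ is a balanced exchange.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:zoom}]
An exchange which is an involution is a product of finitely many swaps of boxes. Indeed, it interchanges the set moved by $u$ from sheet $s$ to sheet $s'$ with the set moved by $-u$ from $s'$ to $s$, and these are disjoint regions unless they consist of fixed points. The zoom of a swap is realizable by Theorem \ref{thm:swap}. So $ZT$ is realizable for every balanced exchange $T$ of a stack of unit squares.

Now let $g$ be induced on $U\times F$ by a balanced exchange $T$ of $W$. Cut $W\sm(U\times F)$ into small boxes, move each into $U$ in a new sheet, and pad. We may thus assume $W=U\times F'$ with $F'\supset F$. Let $\theta$ be a permutation of $F'$ consisting of one cycle through $F'\sm F$ and one element of $F$. Every cycle of $\theta$ meets $F$, and its first return to $F$ is the identity.

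The map $\theta\circ Z(\theta^{-1}T)$ is realizable. It equals $ZT$ over $\bigcup_k\lambda^kQ$ and equals $\theta$ elsewhere. So almost every orbit meets $U\times F$, and the first return agrees with $Zg$ outside $\bigcup_kh_k(\Lambda_N)\subset\Lambda_{2N}$. Also, $Zg$ moves points by vectors of $\Lambda_{2N}$. Statement (3) of Lemma \ref{lem:closure} completes the proof.
\end{proof}

\section{Computation by translations}\label{sect:comp}
\subsection{Cells and counters}
Fix $d\geq2$. For $\bk=(k_1,\ldots,k_d)\in\N^d$, write $|\bk|=\sum k_i$ and define the {\em cell}
$$C(\bk)=h_{k_1}\circ\cdots\circ h_{k_d}(U)\subset\lambda^{k_1}Q.$$
The cells are disjoint squares, and $C(\bk)$ has side $2^{-d}\lambda^{|\bk|}$. We call $(\bk,s)\in\N^d\times F$ a {\em configuration}, with {\em state} $s$ and with $k_i$ {\em tokens} in counter $i$. A permutation of the configurations which preserves $|\bk|$ acts on $U\times F$, by translating the boxes $C(\bk)\times\{s\}$ onto each other and fixing all other points. We call the permutation {\em realizable} if this action is. Let $\be_1,\ldots,\be_d$ be the standard basis vectors.

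\begin{lemma}[Counter operations]\label{lem:ops}
The following permutations are realizable.
\begin{enumerate}
\item For $I\subset\{1,\ldots,d\}$ and a permutation $\gamma$ of $F$: apply $\gamma$ to the state whenever $k_i=0$ for all $i\in I$.
\item For $i\neq j$ and $s\neq s'$: interchange $(\bk,s)$ with $(\bk-\be_i+\be_j,s')$ whenever $k_i>0$.
\item The first return to $\N^d\times F$ of a realizable permutation of $\N^d\times F'$, where $F'\supset F$, provided that each of its cycles meets $\N^d\times F$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $Z_0g$ act as $h_0gh_0^{-1}$ over $Q$ and trivially elsewhere. The operation $Z_0$ preserves realizability by Lemma \ref{lem:closure}. The required map is $Y_1\cdots Y_d\gamma$, where $Y_i=Z_0$ for $i\in I$ and $Y_i=Z$ otherwise.

(2) First let $j=i+1$, and take a spare state $s''$. Let $\nu$ be the self-similar swap of Theorem \ref{thm:swap} for $\lambda Q\times\{s\}$ and $h_0(\lambda U)\times\{s''\}$. It interchanges $(h_{k+1}(z),s)$ with $(h_k(\lambda z),s'')$ for all $k\in\N$ and $z\in U$. Note that $\lambda h_l=h_{l+1}$. So the involution $\nu_i=Z^{i-1}\nu$ swaps $C(\bk)\times\{s\}$ with $C(\bk-\be_i+\be_{i+1})\times\{s''\}$ whenever $k_i>0$, and fixes the other cells.

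The map $\nu_i$ also moves some points outside the cells. To cancel this, let $\zeta$ interchange $s'$ and $s''$ over all cells, as in (1). Then $\nu_i\zeta\nu_i$ is trivial outside the cells. On the cells it performs the required interchange, and it also interchanges $s'$ and $s''$ when $k_{i+1}=0$. We undo the latter using (1).

For $j>i+1$, argue by induction on $j-i$: conjugate the operation with data $(i+1,j,s'',s')$ by the one with data $(i,i+1,s,s'')$. For $j<i$, note that $(i,j,s,s')$ and $(j,i,s',s)$ define the same involution.

(3) Take $\theta$ as in the proof of Theorem \ref{thm:zoom}. The realizable map $\theta\circ(Z^d\theta)^{-1}$ is trivial over the cells and equals $\theta$ elsewhere. Compose it with the action of the given permutation, and apply statement (3) of Lemma \ref{lem:closure}.
\end{proof}

\subsection{Running a machine}
A {\em counter machine} is a finite program acting on finitely many registers with values in $\N$. An instruction either increments a register, or tests a register and decrements it if it is positive, branching on the outcome. We use the following theorem \cite{Mi67}: from an index for a recursively enumerable set $L\subset\N$, one can compute a counter machine which, started with $n$ in its first register and zero in the others, halts if and only if $n\in L$.

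We need a version that conserves tokens. A {\em token machine} has a finite set $F$ of states, including a start state $s_0$ and two other states called {\em accept} and {\em abort}. These two are {\em terminal}. Each non-terminal state $s$ has one instruction: ``if $k_i>0$, move a token from counter $i$ to counter $j$ and go to $s'$; otherwise go to $s''$.'' Here $i\neq j$ and $s',s''\neq s$. An {\em input} is a configuration of the form $\big((n,0,\ldots,0,r),s_0\big)$.

\begin{lemma}\label{lem:token}
From an index for $L$ one can compute a token machine with these properties.
\begin{enumerate}
\item The run from every configuration reaches a terminal state.
\item Distinct inputs lead to distinct terminal configurations.
\item We have $n\in L$ if and only if the input with data $(n,r)$ is accepted for some $r$.
\end{enumerate}
\end{lemma}
\begin{proof}
The counters are, in order, the input counter, an archive, a waste counter, the registers of a counter machine for $L$, and a reservoir. To increment a register, take a token from the reservoir, and abort if there is none. To decrement a register, move a token to the waste. The program first moves the tokens of counter $1$ to the archive one at a time, incrementing the first register each time. It then runs the counter machine and accepts if that halts. Between any two consecutive instructions, insert one which moves a token from the reservoir to the waste, and aborts if there is none.

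Nothing ever enters the reservoir, which gives (1). Both $k_1+k_2$ and $|\bk|$ are conserved, which gives (2). A halting computation draws finitely many tokens, which gives (3).
\end{proof}

For $E\subset U$, let $\mu_E$ be the involution of $U\times\{1,2,3,4\}$ which applies $(1\,2)(3\,4)$ to the sheets over $E$ and fixes all other points.

\begin{proposition}[Switch]\label{prop:switch}
For each recursively enumerable $L\subset\N$, there is a set $E\subset\bigcup_{n\in L}\lambda^nQ$ which contains a box in $\lambda^nQ$ for every $n\in L$, and for which $\mu_E$ is realizable. An exchange inducing $\mu_E$ can be computed from an index for $L$.
\end{proposition}
\begin{proof}
Take the machine of Lemma \ref{lem:token}, and let $E$ be the union of the cells of its accepted inputs. Join each non-terminal configuration to its successor by an edge. Runs terminate and preserve $|\bk|$, so each component of this graph is a finite tree. It has exactly one terminal configuration, its {\em root}, and at most one input.

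The edges leaving the configurations with a given state are the transpositions of two involutions from Lemma \ref{lem:ops}. One is of type (2), for the case $k_i>0$, and one is of type (1), for the case $k_i=0$. Let $\pi$ be the product of these involutions over all non-terminal states, in any order. On each tree, $\pi$ is a product in which every edge appears once as a transposition. Each successive factor merges two different cycles, because the graph has no circuits. So the cycles of $\pi$ are exactly the trees.

Mark all inputs and roots. Add a second copy of $F$, on which $\pi$ acts trivially, and let $\kappa$ interchange each marked configuration with its copy. This is a product of three operations of type (1). Every cycle of $\kappa\pi$ meets the second copy, since every tree has a root. So the first return $\rho$ of $\kappa\pi$ to the second copy is realizable. View $\rho$ as a permutation of $\N^d\times F$. It sends each marked configuration to the next marked one in its $\pi$-cycle. In particular, it sends each input to its root.

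Now use the states $F\times\{1,2,3,4\}$, and let $\rho$ ignore the second label. Let $\alpha$ apply $(1\,2)$ to this label when the state is {\em accept}. Let $\beta$ apply $(1\,3)(2\,4)$ at inputs. Both are of type (1). The involutions $\beta$ and $\rho^{-1}\alpha\rho$ change only the label, and both are active exactly at the accepted inputs. Hence $(\beta\rho^{-1}\alpha\rho)^2$ applies $(1\,2)(3\,4)$ at accepted inputs and is trivial elsewhere. Discarding the fixed sheets with state other than $s_0$ leaves $\mu_E$.
\end{proof}

\section{Periodic orbits}\label{sect:periodic}
\subsection{An ergodic map and a mirror}
Let $\omega(x)=1$ on $[0,\frac12)$ and $\omega(x)=-1$ on $[\frac12,1)$. Define an exchange of $U$ by
$$S(x,y)=\big(x+\lambda,\ y+\lambda\,\omega(x)\big)\pmod{\Z^2}.$$

\begin{lemma}\label{lem:erg}
The map $S$ is ergodic, and every forward or backward orbit visits every box in $U$ infinitely often.
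\end{lemma}
\begin{proof}
Conze and Keane \cite{CK76} proved that for every irrational $\lambda$, the map $(x,n)\mapsto(x+\lambda,n+\omega(x))$ of $\R/\Z\times\Z$ is ergodic for Haar measure. If $\sum_mf_m(x)e^{2\pi imy}\in L^2$ is $S$-invariant, then each function $f_m(x)e^{2\pi im\lambda n}$ is invariant under their map, and so is constant. Thus $f_0$ is constant and $f_m=0$ for $m\neq0$. So $S$ is ergodic.

The rest is Furstenberg's argument \cite{F61}. As $S$ commutes with vertical translations of the torus, the points generic for area form a union of vertical circles, over a set of $x$ of full measure. Any invariant probability measure projects to Lebesgue measure in $x$. It is therefore carried by these points, and equals area. A limit of the empirical measures of a half orbit also projects to Lebesgue measure. It gives no mass to the discontinuities of $S$, so it is invariant. Hence every half orbit is equidistributed.
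\end{proof}

Let $\widetilde S=S\sqcup S^{-1}\sqcup S\sqcup S^{-1}$. This is a balanced exchange of $U\times\{1,2,3,4\}$ with no periodic points.

\begin{lemma}[Mirror]\label{lem:mirror}
If $E$ contains a box, then every point is periodic under $\mu_E\circ\widetilde S$.
\end{lemma}
\begin{proof}
Given $z\in U$, choose $m<0<n$ with $S^mz,S^nz\in E$. The finite set
$$\{(S^jz,1)~:~m\leq j<n\}\cup\{(S^jz,2)~:~m<j\leq n\}$$
contains $(z,1)$ and $(z,2)$, and the bijection $\mu_E\circ\widetilde S$ maps it into itself. Sheets $3$ and $4$ behave in the same way.
\end{proof}

\subsection{Proofs of the undecidability results}
Let $g$ be an induced map of $H$. Pack an inducing exchange into $U$ and pad it. We call the result $T$ a {\em model} of $g$, and we identify $H$ with its image in $U$. The conditions of Definition \ref{def:real} still hold for some $N$, and they have the following consequences.
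\begin{enumerate}
\item[(a)] A point of $H\sm\Lambda_N$ is $T$-periodic if and only if it is $g$-periodic.
\item[(b)] The map $T$ is almost everywhere periodic if and only if $g$ is. Likewise, $T$ is ergodic if and only if $g$ is.
\item[(c)] If $g$ has no periodic point, then neither does $T$.
\end{enumerate}
For (c), suppose $z$ is $T$-periodic. The pieces of $T$ are half open, so all points of $z+[0,\epsilon)^2$ are periodic for small $\epsilon$. Almost all of their orbits meet $H\sm\Lambda_N$, and (a) applies.

Given a recursively enumerable set $L$, take $E$ from Proposition \ref{prop:switch} and define
$$G_L=\mu_E\circ Z\widetilde S.$$
This map is realizable by Theorem \ref{thm:zoom}. It preserves each $\lambda^nQ\times\{1,2,3,4\}$ and fixes all points outside these sets. Applying the Mirror Lemma in the coordinates $h_n$ gives
\begin{equation}\label{eq:dich}
\text{all points over $\lambda^nQ$ are $G_L$-periodic if $n\in L$, and none are if $n\notin L$.}
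\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:und}]
From $M$, compute an index for the set $L$ which is $\N$ if $M$ halts and is empty otherwise. The corresponding set $E$ contains a box in the first case and is empty in the second. Let $T_M$ be a model of $\mu_E\circ\widetilde S$. Statements (1) and (2) follow from the Mirror Lemma, (b) and (c).

For ergodicity, define an exchange by $\Sigma(z,j)=(z,j+1)$ for $j<4$ and $\Sigma(z,4)=(Sz,1)$. It is ergodic by Lemma \ref{lem:erg}. The induced map $\mu_E\circ\Sigma$ equals $\Sigma$ if $M$ does not halt. If $M$ halts, it fixes $E\times\{1\}$ pointwise and is not ergodic. So its model is ergodic exactly when $M$ does not halt.

Finally, for any rectangle exchange over $K$, the set $P_m$ of points of period at most $m$ is a computable finite union of boxes. Almost every point is periodic exactly when, for every $j\geq1$, some $P_m$ has area greater than $1-1/j$. This is a $\Pi^0_2$ condition. By \eqref{eq:dich} and (b), a model of $G_L$ satisfies it if and only if $L=\N$. The set of indices with $L=\N$ is $\Pi^0_2$-complete.
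\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:single}]
Let $L$ be recursively enumerable but not recursive, and let $T$ be a model of $G_L$. Let $Q_n\subset U$ be the box corresponding to $\lambda^nQ\times\{1\}$. Enlarge $N$ so that $\Lambda_N$ contains all corners of the pieces of $T$.

Given $n$, we can compute a point of $Q_n\cap K^2$ with neither coordinate in $\frac1NA$. This point is regular. By (a) and \eqref{eq:dich}, it is periodic if and only if $n\in L$. This proves (1).

Suppose the area of the periodic set were computable. Given $n$, we could then find $m$ such that the periodic points outside $P_m$ have area less than that of $Q_n$. By (a) and \eqref{eq:dich}, we would have $n\in L$ if and only if $P_m\cap Q_n$ has positive area. This would decide $L$, which proves (2).
\end{proof}

\subsection{Renormalization schemes}\label{sect:schemes}
The following definition extends the recursive tiling property of \cite{LV14}, by allowing several self-similar components and affine changes of scale.

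\begin{definition}
A {\em finite renormalization scheme} consists of polygon exchange maps $T_1,\ldots,T_m$, each with a finite partition into polygons, called {\em atoms}, on which it is a translation. For each $i$, we are given finitely many first return maps of $T_i$, each of which is a copy of some $T_j$ under an affine contraction. Every atom of $T_i$ must be tiled, up to measure zero, by finitely many polygons of two kinds:
\begin{enumerate}
\item polygons of periodic points;
\item translates, under powers of $T_i$, of the contracted atoms of these return maps.
\end{enumerate}
All the polygons are required to have algebraic vertices.
\end{definition}

\begin{proof}[Proof of Corollary \ref{cor:ren}]
It suffices to show that each map in such a scheme has a periodic set of algebraic area. For an atom $a$, let $f(a)$ be the proportion of its area which is periodic. A tile of the second kind which is a copy of an atom $b$ has periodic proportion $f(b)$.

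Define a finite Markov chain on the atoms together with an absorbing state $*$, and set $f(*)=1$. From $a$, choose a tile with probability proportional to its area. Move to $*$ if the tile is of the first kind, and otherwise move to the atom of which it is a copy. The transition probabilities are algebraic, and $f$ is harmonic.

On a closed communicating class of atoms, $f$ has a constant value $c$. By iterating the tilings, an atom of this class is tiled by arbitrarily small polygons, each with periodic proportion $c$. The indicator function of the periodic set therefore equals $c$ almost everywhere on the atom, so $c\in\{0,1\}$. It follows that each $f(a)$ is a sum of absorption probabilities of the chain, and these are algebraic numbers.
\end{proof}

\end{document}
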